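# Ferromagnetism in the Hubbard Δ chain: A proof at finite repulsion, from the insulator to the metal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hubbard chain of triangles studied by Penc, Shiba, Mila and Tsukagoshi has a fully polarized ground state at finite Coulomb repulsion, with a threshold independent of the length. When the apex level lies below its flat-band value, the result holds for arbitrary positive hoppings and at every density between zero and half filling. The proof rests on total positivity and uses no expansion in the hoppings. Above the flat-band value we prove the same result up to quarter filling in the strong coupling regime. If the hopping to the apex is large, the two regions together contain every on-site energy except the flat-band point.

## I. INTRODUCTION

Whether a spin-independent repulsion can align the spins of moving electrons is an old question with few exact answers. It cannot in a chain with nearest-neighbor hopping [1]. Nagaoka showed that it can for one hole and infinite repulsion [2]. Mielke and Tasaki found ferromagnets with a flat band [3], and Tasaki extended their result to specially constructed dispersive bands [4]; see also Ref. [5]. The dispersive examples are insulators.

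Less is known for metals. Perron–Frobenius arguments apply to certain one-dimensional models, notably that of Tanaka and Idogaki [6,7], and to multi-orbital models with Hund's coupling [8]. In higher dimensions, Tanaka and Tasaki take both the repulsion and the band gap to infinity [9]. To our knowledge, no published proof for a purely on-site Hubbard interaction combines a finite repulsion with a nonzero density of carriers.

We give such a proof for the Δ chain of Penc, Shiba, Mila and Tsukagoshi [10], which is their model at $t=0$. The sites are $x=1,\dots,L$, with $L=2M+1$ and open ends. Even sites are called `c` sites and odd sites `d` sites. The Hamiltonian is

$$
H=\sum_{x,y,\sigma}h_{xy}c^\dagger_{x\sigma}c_{y\sigma}+U\sum_{x\ \rm even}n_{x\uparrow}n_{x\downarrow}+U'\sum_{x\ \rm odd}n_{x\uparrow}n_{x\downarrow}. \tag{1}
$$

The symmetric matrix $h$ has entries $h_{x,x+1}=-t'$, $h_{x,x+2}=s$ for even $x$, and $h_{xx}=\varepsilon_0$ for odd $x$. We take $s,t'>0$; the sign of $t'$ is a choice of gauge. The triangles are $(x-1,x,x+1)$ with $x$ odd. There are $N$ electrons, and $n=N/L$. The lower band is flat when

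$$\rho\equiv\varepsilon_0-\varepsilon_{\rm FB}=0,\qquad \varepsilon_{\rm FB}=t'^2/s-2s .$$

Penc *et al.* identified a ferromagnetic ring exchange on the triangles. Using perturbation theory, single-spin-flip stability and small clusters, they found a wide ferromagnetic region on both sides of the flat band for $n\le 1/2$. Later numerical work supports ferromagnetism in this and closely related chains [11–13]. A proof faces a sign problem: the hopping is frustrated, so the Perron–Frobenius theorem does not apply to $H$ even at $U=\infty$.

This leaves two questions:

1. Is the polarized state the true ground state of a long chain at finite $U$, far from the flat band and outside perturbation theory?
2. Does this remain true in the metal, and above quarter filling?

## II. SUMMARY OF THE RESULTS

Let $e_1\le\dots\le e_L$ be the levels of $h$, and put $E_F=e_1+\dots+e_N$. We call the system *saturated* if its ground states are exactly the $N+1$ members of the spin multiplet of the polarized Fermi sea.

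**Theorem 1.** *Let $s,t'>0$, $\varepsilon_0<\varepsilon_{\rm FB}$ and $\nu>0$. There are finite $U_0$ and $L_0$, depending only on these four numbers, such that the system is saturated whenever*

$$L\ge L_0,\qquad \nu\le n\le1-\nu,\qquad U,U'\ge U_0 .$$

**Theorem 2.** *For every $\nu>0$ there are $C_0,C,L_0$, depending only on $\nu$, with the following property. Let $\varepsilon_0>\varepsilon_{\rm FB}$ and $\Delta\equiv\varepsilon_0+2s\ge C_0\max(s,t')$. Then the system is saturated whenever $L\ge L_0$, $\nu L\le N\le M$ and*

$$U,U'\ge C\Big[\Delta+\frac{s^2+t'^2}{J_0}\Big],\qquad J_0=\min\Big(\frac{s\rho}{\Delta},\frac{st'^2}{\Delta^2}\Big).$$

Away from $n=1/2$ these ground states are metallic. They are Fermi seas in a dispersive band, and their charge gap $e_{N+1}-e_N$ is $O(1/L)$.

For $s=t'$, Theorem 1 covers the whole half-line $\varepsilon_0<-s$ of the phase diagram of Ref. [10]. This includes the band-touching point $\varepsilon_0=-2s$, which was left unresolved there. It also covers $1/2<n<1$, which was not considered there. For $t'\le s$ and $\varepsilon_0\to\infty$, the threshold of Theorem 2 has the order $s\varepsilon_0^2/t'^2$ predicted in Ref. [10].

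Since $\rho>0$ means $\Delta>t'^2/s$, the two theorems combine as follows.

**Corollary.** *If $t'/s\ge\max(C_0,1)$, then for every $\varepsilon_0\neq\varepsilon_{\rm FB}$ long chains with $\nu L\le N\le M$ are saturated above a finite repulsion independent of $L$.*

The flat-band point must be excluded, because its ground states are degenerate in spin below quarter filling [3]. For smaller $t'/s$ we prove nothing in the window $\varepsilon_{\rm FB}<\varepsilon_0<C_0\max(s,t')-2s$. The constants are not optimized.

The argument has three parts.

*a. Large $U$, any $\varepsilon_0$.* It suffices to show that the $U=\infty$ chain dominates a Heisenberg ferromagnet on the squeezed spins, with a coupling independent of $L$ (Sec. III).

*b. Below the flat band.* Although $h$ is frustrated, a resolvent of $h$ is totally nonnegative. This gives inequalities between the amplitudes of the Fermi sea, and a description of it by nonintersecting paths (Sec. IV).

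*c. Above the flat band.* We isolate the ring exchange of Ref. [10] and bound the remainder (Sec. V).

## III. EFFECTIVE SPIN CHAIN IN THE STRONG COUPLING LIMIT

### A. Squeezed representation

We use the ordered basis $c^\dagger_{x_1\sigma_1}\cdots c^\dagger_{x_N\sigma_N}|0\rangle$, with $X=(x_1<\dots<x_N)$, as in Refs. [6,14]. A state without double occupancy is then a function $\Phi(X)\in(\mathbb C^2)^{\otimes N}$. Let $H_\infty$ be $H$ restricted to such states.

Let $H_0=d\Gamma(h)$ be the Hamiltonian of $N$ spinless fermions, acting on $X$ alone. We write $\Gamma(A)$ for the matrix of $N\times N$ minors of a matrix $A$. For $\mu\in[e_N,e_{N+1}]$, in terms of level occupations,

$$
H_0-E_F=\sum_{k\le N}(\mu-e_k)(1-n_k)+\sum_{k>N}(e_k-\mu)n_k . \tag{2}
$$

Let $\Pi_k$ be the singlet projector for spins $k$ and $k+1$. Let $P_k$ be the indicator that $x_k$ is even and $x_{k+1}=x_k+2$. Define

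$$
Q=\langle\Phi,(H_\infty-E_F)\Phi\rangle,\qquad Q_0=\langle\Phi,(H_0-E_F)\Phi\rangle,
$$
$$
Y=\sum_k\|\Pi_k\Phi\|^2,\qquad S_c=\sum_k\|P_k\Pi_k\Phi\|^2 .
$$

A *doubly filled triangle* $\tau$ is a triangle together with a placement of $N-2$ particles outside it. The other two particles, with labels $k$ and $k+1$, have three configurations:

$$1=(x-1,x),\qquad 2=(x-1,x+1),\qquad 3=(x,x+1).$$

Write $\Phi_a$ for the value of $\Pi_k\Phi$ in configuration $a$. Only the hop $1\leftrightarrow3$ reorders electrons. Its amplitude is $-s(1-2\Pi_k)$ in $H_\infty$ and $-s$ in $H_0$. Therefore

$$
Q-Q_0=4s\sum_\tau{\rm Re}\langle\Phi_1,\Phi_3\rangle,\qquad S_c=\sum_\tau\|\Phi_2\|^2,\qquad \sum_\tau\big(\|\Phi_1\|^2+\|\Phi_3\|^2\big)\le Y . \tag{3}
$$

We shall bound $Y$ through a spinless statement about *marked pairs*. Suppose that for every set $I\subset\{1,\dots,N-1\}$,

$$
|I|\le a\,(H_0-E_F)+b\sum_{i\in I}P_i . \tag{4}
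$$

The $\Pi_k$ with even $k$ commute with one another, with $H_0$ and with the $P_i$. In each of their joint eigenspaces, apply (4) to $I=\{k\text{ even}:\Pi_k=1\}$. Doing the same for odd $k$ and adding gives

$$
Y\le 2aQ_0+bS_c . \tag{5}
$$

### B. Finite repulsion

**Proposition.** *Suppose that $e_N<e_{N+1}$, and that $Q\ge JY$ with $J>0$ for all states with particle number between $N/2$ and $N$. Then the system is saturated for $U,U'\ge C[\|h\|+J+(s^2+t'^2)/J]$, where $C$ is an absolute constant.*

*Proof.* Let $\Pi_{xy}$ project on states in which $x$ and $y$ are singly occupied and form a singlet. Let $W$ be the sum of $\Pi_{xy}$ over all bonds. The electrons on a bond have labels differing by one or two, and the transposition $(k,k+2)$ is a product of three adjacent ones. Hence, without double occupancy, $W\le C_1\sum_k\Pi_k$ with an absolute constant $C_1$. Put $j=J/2C_1$, so that

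$$\langle H_\infty-jW-E_F\rangle\ge Q/2\ge0 .$$

Split $c_{x\sigma}=\tilde c_{x\sigma}+\hat c_{x\sigma}$, with $\hat c_{x\sigma}=c_{x\sigma}n_{x\bar\sigma}$. Let $D_x=n_{x\uparrow}n_{x\downarrow}$ and $D=\sum_xD_x$. The terms $\hat c^\dagger\hat c$ of the kinetic energy sum to at least $-C\|h\|D$. The operator $O=\sum_\sigma\hat c^\dagger_{x\sigma}\tilde c_{y\sigma}$ has norm $\sqrt2$ and satisfies $O=D_xO\Pi_{xy}$. Thus

$$h_{xy}(O+O^\dagger)\ge-\tfrac j2\Pi_{xy}-\tfrac{4h_{xy}^2}{j}D_x .$$

With $\tilde H=\sum h_{xy}\tilde c^\dagger_{x\sigma}\tilde c_{y\sigma}$ we obtain

$$
H\ge\tilde H-jW+\Big[\min(U,U')-C\|h\|-C\,\frac{s^2+t'^2}{j}\Big]D . \tag{6}
$$

The right side conserves every $D_x$. When the doubly occupied sites are fixed, $\tilde H-jW$ is the restriction of $H_\infty-jW$, for $N-2D$ electrons, to states that avoid those sites.

For $D\le N/4$ this operator is at least $E_F(N-2D)\ge E_F(N)-2\|h\|D$. For $D>N/4$ it is at least $-(\|h\|+2j)N\ge E_F(N)-8(\|h\|+j)D$.

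Under the stated condition on $U$ and $U'$, the right side of (6) therefore exceeds $E_F$ strictly for $D\ge1$. For $D=0$ it exceeds $E_F$ by at least $Q/2$. The polarized Fermi sea has energy $E_F$, so every ground state has $D=0$ and $Q=Y=0$. Its spin part is then totally symmetric. By (3) it has $Q_0=0$, so its spatial part is the nondegenerate Fermi sea. ∎

It remains to prove $Q\ge JY$ uniformly in $L$. The proposition is then applied with $\nu$ replaced by $\nu/2$.

## IV. STABILITY OF FERROMAGNETISM BELOW THE FLAT BAND ($\rho<0$)

In this section $c$ and $C$ denote positive constants depending only on $s,t',\varepsilon_0,\nu$, and $L$ is large.

### A. Amplitudes of the Fermi sea

Put $\lambda=t'/s$, $\alpha=\sqrt{-\rho/s}$ and $E_*=\varepsilon_0-t'^2/s$. Completing the square on each triangle, as in Ref. [3], gives $h-E_*=sG^TG$, where

$$
(Gu)(x)=\begin{cases}\lambda u(x)-u(x-1)-u(x+1),&x\text{ odd},\\ \alpha u(x),&x\text{ even},\end{cases}
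$$

and $u(0)=u(L+1)=0$. The inverse $A=G^{-1}$ is again tridiagonal. Its nonzero entries are positive:

$$
A(x,x)=\frac1\alpha\quad(x\text{ even}),\qquad A(x,x)=\frac1\lambda,\quad A(x,x\pm1)=\frac1{\alpha\lambda}\quad(x\text{ odd}).
$$

These entries *do not cross*: if $A(x,y)A(x',y')\ne0$ and $x<x'$, then $y\le y'$. Only the identity permutation therefore contributes to a minor:

$$
\Gamma(A)(X,X')=\prod_kA(x_k,x'_k)\ge0 . \tag{7}
$$

This is the classical setting of oscillation matrices and nonintersecting paths [15].

The matrix $\Gamma(AA^T)$ is nonnegative. It is irreducible, since it can move any particle to an adjacent empty site. Because $AA^T=s(h-E_*)^{-1}$, its top eigenvector is the Fermi sea $\psi$. The Perron–Frobenius theorem gives $\psi(X)>0$ and $e_N<e_{N+1}$.

**Lemma 1.** *If a triangle contains one particle, and the other particles are fixed, then*

$$
\lambda\psi(x)\ge\psi(x-1)+\psi(x+1). \tag{8}
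$$

*In a doubly filled triangle the amplitudes $\psi_1,\psi_2,\psi_3$ obey*

$$
\frac{\psi_2}{\lambda}\le\min(\psi_1,\psi_3)\le\frac{2+\alpha^2}{\lambda}\,\psi_2 . \tag{9}
$$

*Proof.* We have $\psi=\Gamma(A)\psi'$, where $\psi'\propto\Gamma(A)^T\psi$ is positive. For odd $x$ and all $y$, $\lambda A(x,y)\ge A(x-1,y)+A(x+1,y)$. Inserting this in (7) gives (8) and the first inequality of (9).

For the second inequality we pass to holes. Let $G_+$ be $G$ with its entries replaced by their moduli. Its nonzero entries are in the same places as those of $A$. By Jacobi's formula for complementary minors, $\Gamma(A)(X,X')=\det A\cdot\Gamma(G_+)(X'^c,X^c)$. So $v(Z)=\psi(Z^c)$ is the top eigenvector of $\Gamma(G_+)^T\Gamma(G_+)$ for $L-N$ holes.

Fix the holes outside the triangle and display only the position of the remaining one. Then $\psi_3=v(x-1)$, $\psi_2=v(x)$ and $\psi_1=v(x+1)$. Set $v(x-2)=0$ if $x-2$ already carries a hole. We claim that

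$$
\lambda v(x-1)\le(1+\alpha^2)v(x)+v(x-2), \tag{10}
$$
$$
v(x-2)\,v(x+1)\le v(x-1)\,v(x). \tag{11}
$$

Multiplying (10) by $\psi_1$ and using (11) gives $\lambda\psi_1\psi_3\le(1+\alpha^2)\psi_1\psi_2+\psi_2\psi_3$, which implies (9).

To prove (10), expand the eigenvalue equation for $v$ as a sum over two steps. In the first step, a hole on an odd site stays there, with weight $\lambda$. The hole at $x-1$ goes to $x-2$, $x-1$ or $x$, with weights $1,\alpha,1$.

The terms in which it goes to $x-2$ sum to $v(x-2)/\lambda$, and those in which it goes to $x$ sum to $v(x)/\lambda$. In the remaining terms it follows $x-1\to x-1\to x-1$, with weight $\alpha^2$. Replace this path by $x\to x\to x-1$, of weight $\lambda$. The replacement is allowed because the next hole starts at $x+2$ or beyond. It is an injection into the terms of $v(x)$, and (10) follows.

To prove (11) we shift and sort paths, a device used for Schur functions in Ref. [16]. We need the four functions theorem [17]. It states that if $f_1,\dots,f_4\ge0$ on a finite distributive lattice satisfy $f_1(\xi)f_2(\xi')\le f_3(\xi\vee\xi')f_4(\xi\wedge\xi')$, then $\sum f_1\sum f_2\le\sum f_3\sum f_4$.

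Up to normalization, $v(Z)$ is the limit as $q\to\infty$ of the total weight of ordered families of $2q$-step paths in $[1,L]$ that start at $Z$. The weights are products of entries of $G_+$, and are invariant under a shift by two sites.

Let $Z$ and $Z'$ have the displayed hole at $x-2$ and $x+1$, respectively. Let $\xi$ be a family in $[3,L+2]$ starting at $Z+2$, and $\xi'$ a family in $[1,L]$ starting at $Z'$. Their pointwise maximum is an ordered family in $[3,L+2]$, and their minimum is one in $[1,L]$. Because steps do not cross, the product of the two weights is unchanged.

Apply the theorem to the weight functions of these four classes of families, and let $q\to\infty$. This gives

$$v(Z)\,v(Z')\le v\big(Z\vee(Z'-2)\big)\,v\big((Z+2)\wedge Z'\big),$$

which is (11). ∎

### B. Energy of a triangle

Write $\Phi=\psi f$. Since $H_0\psi=E_F\psi$,

$$
Q=\sum_{\{X,X'\}}\big[-H_0(X,X')\big]\psi(X)\psi(X')\,\|f(X)-\mathcal P f(X')\|^2 . \tag{12}
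$$

Here $\mathcal P=1-2\Pi_k$ for the hops $1\leftrightarrow3$, and $\mathcal P=1$ otherwise. The only negative terms come from a hop between `c` sites across an empty apex. The two end bonds contribute nonnegative terms. We group all other terms by triangle and by the positions of the outside particles.

For a singly filled triangle, put $p_\pm=\psi(x\pm1)$ and $u_\pm=f(x\pm1)-f(x)$. By (8), its three terms sum to

$$
s\Big[\lambda\psi(x)\big(p_-\|u_-\|^2+p_+\|u_+\|^2\big)-p_-p_+\|u_--u_+\|^2\Big]\ge s\|p_-u_-+p_+u_+\|^2\ge0 .
$$

This removes the sign problem.

For a doubly filled triangle, put $f_a=\Phi_a/\psi_a$. Its contribution $q_\tau$ is at least its singlet part:

$$
q_\tau\ge s\Big[\lambda\psi_1\psi_2\|f_1-f_2\|^2+\lambda\psi_2\psi_3\|f_2-f_3\|^2+\psi_1\psi_3\|f_1+f_3\|^2\Big].
$$

Each $2f_a$ is a signed sum of the three vectors appearing here. The Cauchy–Schwarz inequality gives

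$$
4\|f_a\|^2\le\frac{q_\tau}{s}\Big[\frac1{\lambda\psi_1\psi_2}+\frac1{\lambda\psi_2\psi_3}+\frac1{\psi_1\psi_3}\Big].
$$

By (9), the bracket is at most $C/\psi_2^2$, and also at most $C/\min(\psi_1,\psi_3)^2$. Hence

$$\|\Phi_2\|^2+\min\big(\|\Phi_1\|^2,\|\Phi_3\|^2\big)\le Cq_\tau .$$

We sum over $\tau$ and use (3). In the product $\|\Phi_1\|\|\Phi_3\|$, the smaller factors are controlled by $Q$ and the larger ones by $Y$. The result is

$$
Q\ge0,\qquad S_c\le CQ,\qquad Q_0\le Q+C\sqrt{QY}. \tag{13}
$$

### C. Marked pairs

**Lemma 2.** *For $\nu\le n\le1-\nu$, inequality (4) holds with $a=b=C$.*

*Proof.* Replace $I$ by its larger half, and reflect the chain if necessary. We may then assume that $i\le N/2$ for all $i\in I$.

*Transfer matrix.* Define $\mathcal K\ge0$ by $e^{-\mathcal K}=\Gamma(AA^T)/\|\Gamma(AA^T)\|$. It has the form (2), with $e_k$ and $\mu$ replaced by $\log(e_k-E_*)$ and $\log(\mu-E_*)$. Since $c\le h-E_*\le C$,

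$$c\,\mathcal K\le H_0-E_F\le C\,\mathcal K .$$

Let $V=\zeta\sum_{i\in I}P_i$, with $0<\zeta\le1$. Let $\Lambda$ be the top eigenvalue of $\mathcal T=e^{-\mathcal K}e^{-V}e^{-\mathcal K}$, and $\varphi>0$ its normalized eigenvector. Then $e^{-V}\le\Lambda e^{2\mathcal K}$. The logarithm is operator monotone, so

$$
2\mathcal K+V\ge-\log\Lambda . \tag{14}
$$

Also $\Lambda\ge e^{-\zeta|I|}$ and $\|e^{\mathcal K}\varphi\|\le1/\Lambda$. Jensen's inequality then gives

$$
\langle\varphi,\mathcal K\varphi\rangle\le\zeta|I| . \tag{15}
$$

*Paths.* Let $m$ be odd and put $T=2m$. Expanding $\langle\varphi,\mathcal T^m\varphi\rangle$ by (7) defines a probability measure on ordered paths $X(t)$, $|t|\le T$. Its weight is the product of the following factors:

- $A(x_k(t),x_k(t+1))$ for each even $t$ and each $k$;
- $A(x_k(t+1),x_k(t))$ for each odd $t$ and each $k$;
- $e^{-V(X(t))}$ for each $t\in4\mathbb Z$;
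- $\varphi(X(T))\,\varphi(X(-T))$.

A particle may always stay where it is. It may move by one site from $(x,t)$ exactly when $x+t$ is odd. These rules are symmetric under $t\to-t$.

We have $1\ge\langle\varphi,e^{-2\mathcal K}\varphi\rangle=\Lambda\,\mathbb E\,e^{V(X(0))}$, and therefore

$$
-\log\Lambda\ge\zeta\sum_{i\in I}\mathbb E\,P_i(X(0)). \tag{16}
$$

The slices $t\equiv2\pmod4$ form a stationary reversible Markov chain with law $\varphi^2$. Its transition operator has spectrum in $[0,1]$, where $1-z^j\le j(1-z)$. As in Ref. [18], the mean square displacement in $j$ steps is thus at most $j$ times that in one step:

$$
\mathbb E\,|x_k(\pm T)-x_k(2)|^2\le4(T+2). \tag{17}
$$

*A typical event.* Let $y_k=x_k-k$ be the number of holes to the left of particle $k$. Take $\theta$ from Lemma 3 of the Appendix, with $\epsilon=1/8$. Put $R=\theta m/4$ and $\ell=\lceil4m/\theta\rceil$. Let $\mathcal G_i$ be the event that

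1. $x_{i+1}(2)-x_i(2)\le R$;
2. $|x_k(\pm T)-x_k(2)|\le R$ for $k=i$ and $k=i+m$;
3. $y_{i+m}(2)-y_i(2)\ge4R$ and $y_{i+\ell}(2)-y_i(2)\ge4m$.

For large $L$ we have $i+\ell\le N$. By Lemma 3, (15) and (17), the probability that $\mathcal G_i$ fails, averaged over $i\in I$, is at most $\frac14+C/m+C\zeta$. Fix $m$ large, with $R\ge2$, and $\zeta$ small, so that this is at most $\frac12$.

*A local modification.* On $\mathcal G_i$, let $p$ be the smallest even integer with $p\ge x_{i+1}(0)$. Put $y^*=p+1-i$. Condition 1 gives $y^*\le y_i(2)+R+4$. Define

$$
l_0(t)=p-(|t|-1)_+,\qquad l_j(t)=p+1+j-(|t|-j)_+\quad(1\le j<\ell).
$$

These paths are strictly ordered and obey the step rules on $\mathbb Z$. Replace $x_{i+j}(t)$ by $\max(x_{i+j}(t),l_j(t))$. The new paths obey the step rules because steps do not cross.

The end points do not change. For $j\le m$,

$$l_j(\pm T)-(i+j)\le y^*-m\le y_i(\pm T)\le y_{i+j}(\pm T).$$

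For $j>m$,

$$l_j(\pm T)-(i+j)\le y^*\le y_{i+m}(\pm T)\le y_{i+j}(\pm T).$$

There is also no collision with particle $i+\ell$, because $y_{i+\ell}(t)\ge y_i(2)+4m-(T+2)\ge y^*$ for all $|t|\le T$.

The new family is therefore allowed, and it has $x_i(0)=p$ and $x_{i+1}(0)=p+2$. At most $2T\ell$ coordinates have changed, so the weight changes by a bounded factor. The map has at most $3^{2T\ell}$ preimages. It follows that $\mathbb E\,P_i(X(0))\ge c\,\mathbb P(\mathcal G_i)$.

Now (14) and (16) give $2\mathcal K+V\ge c\,\zeta|I|/2$, which proves the lemma. ∎

Combining Lemma 2 with (5) and (13), we find $Y\le C(Q+\sqrt{QY})$. Hence $Y\le CQ$, and the proposition yields **Theorem 1**. ∎

## V. FERROMAGNETISM ABOVE THE FLAT BAND ($\rho>0$)

In this section constants depend only on $\nu$, and $\nu L\le N\le M$. Put

$$g=t'/\Delta,\qquad s_*=s\rho/\Delta\in(0,s).$$

Both $g$ and $s/\Delta$ are at most $1/C_0$, and we take $C_0$ large.

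### A. The lower band

Let $B$ map functions on `c` sites to functions on `d` sites by $(Bu)(x)=u(x-1)+u(x+1)$. Put $K=B^TB$. Its eigenvalues $\kappa_1<\dots<\kappa_M$ lie in $(0,4)$.

If $Ku=\kappa u$, then $u+\gamma Bu$ is an eigenvector of $h$ with energy $\omega-2s$, provided that

$$
\omega=\frac{s\rho\kappa}{\Delta+s\kappa-\omega},\qquad\gamma=\frac{t'}{\Delta-\omega}.
$$

For complex $|\kappa|\le8$, the first equation is a contraction on the disc $|\omega|\le16s_*$. Its solution is analytic, with $\omega=s_*\kappa[1+O(s/\Delta)]$. Consequently $d\omega/d\kappa\ge s_*/2$ on $[0,4]$, and $|\gamma-g|\le Cgs_*/\Delta$.

The other levels have $\omega$ replaced by $\Delta+s\kappa-\omega$ or by $\Delta$. They lie at least $\Delta/2$ above the lower band. In particular $e_N<e_{N+1}$.

The rotation $e^{\mathcal A}$ maps the `c` subspace onto the lower band, where

$$
\mathcal A=B\chi(K)-\chi(K)B^T,\qquad\chi(\kappa)=\frac{\arctan(\gamma\sqrt\kappa)}{\sqrt\kappa}.
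$$

The function $\chi$ is analytic and $O(g)$ for $|\kappa|\le8$. Expanding it in powers of $K$ gives $|\mathcal A_{xy}|\le Cg\,2^{-|x-y|/2}$.

Let $h_{\rm ref}$ equal $K$ on the `c` sites and $5$ on the `d` sites. Put $\mathcal Q=d\Gamma(h_{\rm ref})-\sum_{k\le N}\kappa_k$ and $\mathcal W=\Gamma(e^{\mathcal A})$. By (2) with $\mu=e_N$,

$$
H_0-E_F\ge\tfrac12s_*\,\mathcal W\mathcal Q\mathcal W^\dagger . \tag{18}
$$

### B. Marked pairs

We first prove (4) for $\mathcal Q$. This operator conserves the set of occupied `d` sites, and it is at least their number $N_d$. Fix that set, and number the `c` sites by $j=1,\dots,M$.

After a diagonal change of signs, the remaining particles hop with amplitude $-1$. Their ground state is the Vandermonde function

$$
\psi=\prod_a(1-z_{j_a}^2)^{1/2}\prod_{a<b}(z_{j_a}-z_{j_b}),\qquad z_j=\cos\frac{\pi j}{M+1}.
$$

As in (12), $\langle\mathcal Q\rangle$ is at least the sum of the edge terms $\psi(X)\psi(X')|f(X)-f(X')|^2$.

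Suppose that particles $i$ and $i+1$ occupy `c` sites $a<b\le a+r$. With the others fixed, $\psi=u(a)u(b)(z_a-z_b)$, where $\log u$ is a concave function of $z$ on $[z_b,z_a]$. Hence $u(j)\ge\min(u(a),u(b))$ for $a\le j\le b$.

Move the particle with the smaller value of $u$ toward the other until they are neighbors. Successive differences $z_j-z_{j+1}$ have ratios in $[1/3,3]$. Along this path, therefore, $\psi\ge c_r\psi(X)$, where $X$ is the starting configuration.

By Cauchy–Schwarz, $|\Phi(X)|^2$ is at most $C_r$ times the sum of the edge terms along the path and of $|\Phi|^2$ at its end. At the end, $P_i=1$. Each edge, and each end point with its label $i$, is used at most $2r$ times. At most $2N_d$ marked pairs contain a `d` particle. Thus

$$
\sum_{i\in I}\mathbf 1(x_{i+1}-x_i\le2r)\le C_r\Big(\mathcal Q+\sum_{i\in I}P_i\Big).
$$

For a large fixed $r$, Lemma 3 and Markov's inequality bound the sum of the complementary indicators by $|I|/2+C\mathcal Q$. Hence

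$$
|I|\le C\Big(\mathcal Q+\sum_{i\in I}P_i\Big). \tag{19}
$$

A hop from $x$ to $y$ changes $P_i$ only if the closed interval between $x$ and $y$ contains $x_i$ or $x_{i+1}$. The absolute row sums of the Hermitian matrix $[d\Gamma(\mathcal A),P_i]$ are therefore at most $Cg\sum_{q\ge1}(q+1)2^{-q/2}$. It follows that

$$\|\mathcal WP_i\mathcal W^\dagger-P_i\|\le Cg .$$

Conjugate (19) by $\mathcal W$, use (18), and absorb the error $Cg|I|$. This gives (4) with $a=C/s_*$ and $b=C$. By (5),

$$
Y\le C\,(Q_0/s_*+S_c). \tag{20}
$$

### C. The ring exchange

For the triangle with apex $x$, introduce the one-particle vector

$$\beta_x=|x\rangle-g|x-1\rangle-g|x+1\rangle .$$

Split it as $\beta_x=\beta_x^-+\beta_x^+$, where $\beta^-_x$ lies in the lower band and $\beta_x^+$ is orthogonal to that band. We have $\langle\beta_x,u+\gamma Bu\rangle=(\gamma-g)(Bu)(x)$, so $\|\beta_x^-\|\le Cgs_*/\Delta$.

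Let $c(\cdot)$ denote spinless annihilation operators, acting on $X$ only. Since $\sum_x|\beta_x\rangle\langle\beta_x|\le2$, Eq. (2) gives

$$\sum_x\|c(\beta_x^+)\Phi\|^2\le4Q_0/\Delta .$$

Define the projectors

$$\mathcal R_z=\sum_k\mathbf 1(x_k=z)\Pi_k,\qquad \mathcal R'_z=\sum_k\mathbf 1(x_{k+1}=z)\Pi_k .$$

Up to signs, the vectors $\Phi_1-g\Phi_2$ at this triangle are distinct components of $\mathcal R_{x-1}c(\beta_x)\Phi$. Likewise the vectors $\Phi_3-g\Phi_2$ are distinct components of $\mathcal R_{x+1}c(\beta_x)\Phi$.

Removing a particle lowers the labels to its right by one. If $u_<$ and $u_>$ are the parts of a vector $u$ to the left and right of $z$, then

$$\mathcal R_z\,c(u)=c(u_>)\mathcal R_z+c(u_<)\mathcal R'_z .$$

Moreover $\sum_z\|\mathcal R_z\Phi\|^2=\sum_z\|\mathcal R_z'\Phi\|^2=Y$. Taking $u=\beta_x^-$, we obtain

$$
\sum_\tau\big(\|\Phi_1-g\Phi_2\|^2+\|\Phi_3-g\Phi_2\|^2\big)\le C\Big[\frac{Q_0}{\Delta}+\frac{g^2s_*^2}{\Delta^2}Y\Big].
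$$

For any three vectors, ${\rm Re}\langle a+b,a+b'\rangle\ge\frac12\|a\|^2-\frac32(\|b\|^2+\|b'\|^2)$. With $a=g\Phi_2$, Eq. (3) becomes

$$
Q\ge Q_0+2sg^2S_c-Cs\Big[\frac{Q_0}{\Delta}+\frac{g^2s_*^2}{\Delta^2}Y\Big].
$$

The term $sg^2S_c$ is the third-order ring exchange of Ref. [10]. By (20) and $s_*<s$, the last term is at most $Q_0/2+sg^2S_c$ once $C_0$ is large. Using (20) again,

$$Q\ge\tfrac12Q_0+sg^2S_c\ge c\min(s_*,sg^2)\,Y=cJ_0Y .$$

Since $\|h\|\le C\Delta$ and $J_0\le\Delta$, the proposition yields **Theorem 2**. ∎

## APPENDIX: LONG EMPTY AND FILLED INTERVALS

Let $\mathfrak h$ be either $h$ with $\rho<0$, or $h_{\rm ref}$. Let $\mathcal Q$ be $d\Gamma(\mathfrak h)$ minus its $N$-particle ground-state energy. Put $a_k=x_{k+1}-x_k$, with $x_0=0$ and $x_{N+1}=L+1$.

**Lemma 3.** *Let $n\ge\nu$ and let $L$ be large. In every normalized state, and for every $I$,*

$$\sum_{i\in I}\langle a_i\rangle\le C\big(|I|+\langle\mathcal Q\rangle\big).$$

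*Suppose also that $\mathfrak h=h$ and $n\le1-\nu$. For every $\epsilon>0$ there are $\theta\in(0,\frac14]$ and $C_\epsilon$ such that, for all $m\ge2/\theta$ and $I\subset[1,N-m]$,*

$$\sum_{i\in I}\mathbb P(y_{i+m}-y_i<\theta m)\le\epsilon|I|+C_\epsilon\langle\mathcal Q\rangle .$$

*Proof.* The matrix $\mathfrak h$ is the restriction of a 2-periodic matrix on $\mathbb Z$. Let $e_-$ be the bottom of the spectrum of that matrix. The finite-chain levels sample its bands at equally spaced wave numbers, and the lowest band is not flat. So there is $\eta>0$ such that the $N$th level is at least $e_-+2\eta$.

Given $\delta>0$, take $r$ so large that every interval of $r$ sites supports a unit vector of energy at most $e_-+\eta\delta^2$. Cut the chain into blocks $\Omega$ of $r$ sites, discarding the remainder, and choose such a vector $u_\Omega$ in each block.

Write $u_\Omega=u'_\Omega+u''_\Omega$, where $u'_\Omega$ is the component on levels below $e_-+\eta$. Then $\|u''_\Omega\|\le\delta$. The $u_\Omega$ are orthonormal, so the form (2) of $\mathcal Q$ gives

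$$\sum_\Omega c(u'_\Omega)c^\dagger(u'_\Omega)\le\mathcal Q/\eta .$$

For an integer $m\ge1$, put $w(k)=\sum_{i\in I}2^{-|k-i|/m}$. Then $w\le4m$, $\sum_kw(k)\le4m|I|$ and $w(k\pm1)\le2w(k)$.

Let $N_\Omega$ be the number of particles to the left of $\Omega$. The operator $c(u_\Omega)c^\dagger(u_\Omega)$ commutes with $N_\Omega$ and is at least $\mathbf 1(\Omega\text{ empty})$. In a state $\varphi$, therefore,

$$\big\langle w(N_\Omega)\mathbf 1(\Omega\text{ empty})\big\rangle\le\|w(N_\Omega)^{1/2}c^\dagger(u_\Omega)\varphi\|^2 .$$

Split $u''_\Omega$ into its part to the left of $\Omega$, whose creation operator raises $N_\Omega$ by one, and the rest. This gives

$$\|w(N_\Omega)^{1/2}c^\dagger(u''_\Omega)\varphi\|\le(1+\sqrt2)\,\delta\,\|w(N_\Omega)^{1/2}\varphi\| .$$

Summing over blocks,

$$
\sum_\Omega\big\langle w(N_\Omega)\mathbf 1(\Omega\text{ empty})\big\rangle\le\frac{8m}{\eta}\langle\mathcal Q\rangle+12\delta^2\sum_\Omega\langle w(N_\Omega)\rangle . \tag{21}
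$$

Let $b_k$ be the number of empty blocks with $N_\Omega=k$. At most $b_k+1$ blocks have $N_\Omega=k$, and $a_k\le r(b_k+2)$. Choose $\delta^2=1/24$ and absorb the empty blocks on the right side of (21). The result is

$$
\sum_kw(k)\langle a_k\rangle\le Cm\big(|I|+\langle\mathcal Q\rangle\big). \tag{22}
$$

The case $m=1$ is the first assertion.

For the second assertion, repeat the derivation of (21) at the top of the spectrum, using annihilation operators. The upper band is not flat and $n\le1-\nu$, so (21) holds with "full" in place of "empty". We now keep $\delta$ free, with its corresponding $r$. Set $\theta=1/(4r)$, so that $m\ge8r$.

Within a block, the number of particles to the left of a site varies by at most $r\le m$. Hence

$$\sum_\Omega w(N_\Omega)\le\frac2r\sum_kw(k)a_k .$$

Suppose that $y_{i+m}-y_i<\theta m$. Then $[x_i,x_{i+m}]$ contains at least $m/r-2-\theta m\ge m/(2r)$ full blocks. Each of them has $2^{-|N_\Omega-i|/m}\ge\frac12$. Together with (21) for full blocks and (22), this gives

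$$
\sum_{i\in I}\mathbb P(y_{i+m}-y_i<\theta m)\le C\delta^2|I|+Cr\langle\mathcal Q\rangle ,
$$

with $C$ independent of $\delta$ and $m$. Taking $\delta$ small completes the proof. ∎
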